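# Submodular Maximization under Matroid Constraints by Local Search on Powers of Marginal Values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximization of a non-negative submodular function under $k$ matroid constraints. For every $k\ge4$ and $k$ partition matroids, we give deterministic algorithms with approximation ratio $\frac k2+1+\epsilon$ for monotone functions and $\frac k2+2+\frac2k+\epsilon$ for non-monotone functions. For three partition matroids the ratios are $2.53$ and $4.19$, where the earlier ones were $3+\epsilon$ and $4.5+\epsilon$. These results hold for all $k$-exchange systems. For this class we also prove an unconditional lower bound. It shows that the best ratio for linear objectives is exactly $k/2$ for every $k\ge4$, and that our monotone ratio is within an additive $\frac12$ of optimal. Finally, for $k$ matroids representable over a common field, we obtain the ratios $\frac{k+1}2+\epsilon$, $\frac{k+3}2+\epsilon$ and $\frac{k+5}2+\frac2{k+1}+\epsilon$ for linear, monotone and non-monotone objectives.

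## 1 Introduction

We are given a function $f:2^V\to\mathbb R_+$ on a ground set of size $n$, and a family $\mathcal I\subseteq2^V$ that is closed under taking subsets. The goal is to find $S\in\mathcal I$ maximizing $f(S)$. Write $f(e\mid S)=f(S\cup\{e\})-f(S)$. We assume that $f$ is *submodular*: $f(e\mid S)\ge f(e\mid T)$ whenever $S\subseteq T$ and $e\notin T$. It need not be monotone. Both $f$ and $\mathcal I$ are accessed through oracles. An algorithm has *ratio* $\rho\ge1$ if its output has (expected) value at least $\mathsf{Opt}/\rho$.

We consider two classes of constraints, with $k$ a constant.

- In a *linear $k$-parity system*, each element owns between $1$ and $k$ vectors over some field. A set is feasible if the vectors of its elements form a linearly independent family. By taking a direct sum, this covers the intersection of $k$ matroids representable over a common field. Our algorithm does not need the representation.
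- In a *$k$-exchange system* [FNSW], for all $S,C\in\mathcal I$ there is a bipartite graph between $C\setminus S$ and $S\setminus C$, with maximum degree at most $k$, such that
$$(S\setminus N(X))\cup X\in\mathcal I\qquad\text{for all }X\subseteq C\setminus S.$$
Here $N(X)$ is the neighborhood of $X$. Examples are the intersection of $k$ partition matroids (or of $k$ strongly base orderable matroids), $k$-set packing, and independent sets in $K_{1,k+1}$-free graphs.

**Background.** Lee, Mirrokni, Nagarajan and Sviridenko [LMNS] gave the first constant ratio for non-monotone functions under $k$ matroid constraints, namely $k+2+\frac1k+\epsilon$. For $k\ge2$ partition matroids they obtained $k+1+\frac1{k-1}+\epsilon$, and $k+\epsilon$ for monotone functions. These two bounds were extended to all matroids by Lee, Sviridenko and Vondrák [LSV], and to $k$-exchange systems in [FNSW]. The optimal ratio for a single matroid has recently been characterized [CGL+].

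Berman [B] showed that local search on squared weights has ratio $\frac{k+1}2+\epsilon$ for weighted $k$-set packing; other powers were studied in [BK]. Ward [W] applied this idea to marginal values and obtained $\frac{k+3}2+\epsilon$ for monotone functions over $k$-exchange systems. That analysis needs an exchange graph, which representable matroids need not have. For set packing, Thiery and Ward [TW] reached $\frac k2+\frac16+o(1)$ with larger exchanges, and Neuwohner [N] showed that this kind of local search cannot beat $k/2$. For the most recent bounds on weighted set packing, including $\frac32+\epsilon$ for $k=3$, see [TX, WYY, TZ].

Much more is known as $k\to\infty$. Feldman and Ward [FW] obtained $0.819k+o(k)$ for submodular functions over arbitrary matroids, and Singer and Thiery [ST] obtained $\frac k2+o(k)$ in the monotone case. Hajiaghayi and Mittal [HM] showed that the optimal ratio for linear objectives over $k$ matroids is $(\frac14+o(1))k$.

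**Our Results.** Below, $\epsilon>0$ is any constant.

**(1)** For linear $k$-parity systems, let $\rho=\frac{k+1}2$. We obtain ratio $\rho+\epsilon$ for linear functions, $\rho+1+\epsilon$ for monotone submodular functions, and $\rho+2+\frac1\rho+\epsilon$ for non-negative submodular functions (Section 2). The first two extend the bounds of Berman and Ward to representable matroids.

**(2)** For $k$-exchange systems, and in particular for $k$ partition matroids, the same three bounds hold with $\rho=k/2$ when $k\ge4$, and with $\rho<1.53$ when $k=3$ (Section 3).

**(3)** For every $k\ge3$, no algorithm for $k$-exchange systems that makes polynomially many queries has a constant ratio below $k/2$ for linear functions, or below $1/(1-e^{-2/k})>\frac{k+1}2$ for monotone submodular functions (Section 4). Together with (2), this determines the threshold for linear functions for every $k\ge4$.

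The table compares our ratios with the best explicit ones that we know of. It omits $\epsilon$ and rounds up.

| | $k=3$ | $4$ | $5$ | $6$ | $10$ |
|---|---|---|---|---|---|
| Monotone, matroids [LSV] | 3 | 4 | 5 | 6 | 10 |
| Monotone, representable (here) | 3 | 3.5 | 4 | 4.5 | 6.5 |
| Monotone, $k$-exchange [W] | 3 | 3.5 | 4 | 4.5 | 6.5 |
| Monotone, $k$-exchange (here) | 2.53 | 3 | 3.5 | 4 | 6 |
| Non-monotone [LSV, FNSW] | 4.5 | 5.34 | 6.25 | 7.2 | 11.12 |
| Non-monotone, representable (here) | 4.5 | 4.9 | 5.34 | 5.79 | 7.69 |
| Non-monotone, $k$-exchange (here) | 4.19 | 4.5 | 4.9 | 5.34 | 7.2 |

These results fall short of determining the optimal ratio under $k$ matroid constraints. They give no improvement for $k=2$ and do not cover arbitrary matroids. The lower bound applies to exchange systems and not to matroids; for linear objectives over matroids and large $k$, the algorithm of [HM] is better than ours.

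All the upper bounds come from one local search algorithm. Its analysis rests on a determinantal exchange theorem for (1), and on a dual certificate for local optimality under exchanges of bounded size for (2).

## 2 Matroid Constraints

We first isolate the property of the constraint that the algorithm uses. For a weight function $w$, write $w(Y)=\sum_{e\in Y}w(e)$ and $w^q(Y)=\sum_{e\in Y}w(e)^q$.

Let $\rho,q\ge1$ be rational and let $L$ be a positive integer. Call $\mathcal I$ *$(\rho,q,L)$-comparable* if the following holds for all $S,C\in\mathcal I$ and all non-negative weights $w$ on $S\setminus C$ and $u$ on $C\setminus S$. If
$$u^q(X)\le w^q(Y)\quad\text{whenever }X\subseteq C\setminus S,\ Y\subseteq S\setminus C,\ |X|,|Y|\le L,\ (S\setminus Y)\cup X\in\mathcal I,\tag{1}$$
then $u(C\setminus S)\le\rho\, w(S\setminus C)$.

The algorithm uses ordered marginal values as weights, following Ward [W]. To handle non-monotone functions it maintains several solutions at once, an idea used for greedy algorithms by Feldman, Harshaw and Karbasi [FHK2].

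Assume that every singleton is feasible, and let $M=\max_ef(e\mid\emptyset)\le\mathsf{Opt}$. If $M\le0$, the empty set is optimal. Otherwise let $\eta=\delta M/n$, where $\delta>0$ is a small constant.

> **Algorithm A**, with integer parameters $T\ge m\ge1$.
>
> Maintain ordered lists $S_1,\dots,S_T\in\mathcal I$, initially empty, with each element in at most $m$ lists. Each $e\in S_i$ has an integer label $\ell_i(e)\ge0$. If $e$ is in exactly $m$ lists, let $\mu(e)$ be its smallest label. Otherwise let $\mu(e)=0$.
>
> **Exchange operation.** Choose an index $i$, an ordered set $X=(x_1,\dots,x_p)$ disjoint from $S_i$, and a set $Y\subseteq S_i$, with $|X|,|Y|\le L$ and $(S_i\setminus Y)\cup X\in\mathcal I$. Require each $d_j=f(x_j\mid S_i\cup\{x_1,\dots,x_{j-1}\})$ to be non-negative, and require
> $$\sum_{j}\Big(\big\lfloor(d_j/\eta)^q\big\rfloor-\mu(x_j)\Big)>\ell_i(Y).$$
> Delete $Y$ from $S_i$. Delete each $x_j$ that is in $m$ lists from a list where its label is $\mu(x_j)$. Append $X$ to $S_i$, giving $x_j$ the label $\lfloor(d_j/\eta)^q\rfloor$.
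>
> When no operation applies, return the best of $S_1,\dots,S_T$.

Each operation increases the sum of all labels by at least $1$, and this sum is at most $Tn(n/\delta)^q$. So the running time is polynomial when the parameters are constants.

Put $w_i(e)=\eta\,\ell_i(e)^{1/q}$. When $e$ is inserted, $w_i(e)$ is at most the marginal value of $e$ with respect to its predecessors in $S_i$. By submodularity, later deletions preserve this. Hence
$$w_i(S_i)\le f(S_i).\tag{2}$$

**Lemma 1.** *Suppose $\mathcal I$ is $(\rho,q,L)$-comparable. When Algorithm A stops, every $C\in\mathcal I$ and every $i$ satisfy*
$$f(S_i\cup C)-f(S_i)\le\rho\,w_i(S_i\setminus C)+\eta\sum_{o\in C\setminus S_i}\mu(o)^{1/q}+\delta\,\mathsf{Opt}.$$

**Proof.** Order $C\setminus S_i$ arbitrarily. Let $\gamma(o)$ be the marginal value of $o$ with respect to $S_i$ together with the predecessors of $o$. These values sum to $f(S_i\cup C)-f(S_i)$. With $z^+=\max\{z,0\}$, define
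$$\psi(o)=\big\lfloor(\gamma(o)^+/\eta)^q\big\rfloor,\qquad u(o)=\eta\big((\psi(o)-\mu(o))^+\big)^{1/q}.$$

We claim that $u$ and $w_i$ satisfy (1). Suppose $X,Y$ violate it. We may discard from $X$ the elements with $u(o)=0$, so that $\gamma>0$ on $X$. List $X$ in the chosen order. By submodularity, $d_j\ge\gamma(x_j)$. So $X$ and $Y$ give an exchange operation, which is a contradiction.

It follows that $u(C\setminus S_i)\le\rho\,w_i(S_i\setminus C)$. Since $z\mapsto z^{1/q}$ is subadditive,
$$\gamma(o)\le\eta(\psi(o)+1)^{1/q}\le u(o)+\eta\,\mu(o)^{1/q}+\eta.$$
Summing over $o$ proves the lemma. ∎

**Theorem 2.** *Fix $\rho,q,L$ and $\epsilon>0$. Over $(\rho,q,L)$-comparable systems, there are deterministic polynomial-time algorithms with ratio*

1. *$\rho+\epsilon$ for non-negative linear functions,*
2. *$\rho+1+\epsilon$ for monotone submodular functions,*
3. *$\rho+2+\frac1\rho+\epsilon$ for non-negative submodular functions.*

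**Proof.** Let $C$ be optimal. For the first two parts take $T=m=1$, so that $\mu$ vanishes outside $S_1$. If $f$ is linear, then $w_1(e)\le f(\{e\})$, and Lemma 1 gives $f(C\setminus S_1)\le\rho f(S_1\setminus C)+\delta\,\mathsf{Opt}$. If $f$ is monotone, Lemma 1 and (2) give $f(C)\le(\rho+1)f(S_1)+\delta\,\mathsf{Opt}$.

For the third part choose $T$ and $m$ with $(T-m)/m=\rho$. An element $o\in C$ with $\mu(o)>0$ is missing from $T-m$ lists, and has label at least $\mu(o)$ in the other $m$. Therefore
$$\eta\sum_i\sum_{o\in C\setminus S_i}\mu(o)^{1/q}\le\rho\sum_iw_i(S_i\cap C).$$
Summing Lemma 1 over $i$ and using (2), we get
$$\sum_if(S_i\cup C)\le(\rho+1)\sum_if(S_i)+T\delta\,\mathsf{Opt}.$$

Among the sets $S_i\cup C$, repeatedly replace two incomparable sets by their union and intersection, until the sets form a chain. This does not increase the total value, and it preserves the number of sets containing each element. So the $T-m$ smallest sets of the chain equal $C$. As $f\ge0$, the left side above is at least $(T-m)f(C)$. Hence
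$$(\rho+1)\max_if(S_i)\ge\Big(\frac\rho{\rho+1}-\delta\Big)\mathsf{Opt}.$$
In all three cases, a small enough $\delta$ gives the stated ratio. ∎

We now turn to representable matroids. The following exchange theorem prescribes elements of one basis while respecting a partition of the other. When all blocks are singletons, it is the multiple exchange property of Greene [G] for representable matroids. Oki and Schwarcz [OS] derive other exchange properties from determinant identities. The proof is in Appendix A.

**Theorem 3.** *Let $A$ and $B$ be bases of a finite-dimensional vector space, regarded as disjoint indexed families. Let $A$ be partitioned into blocks, and let $\emptyset\ne Y\subseteq B$. Then there are a union $X$ of at most $|Y|$ blocks and a set $Z$ with $Y\subseteq Z\subseteq B$, such that both $(B\setminus Z)\cup X$ and $(A\setminus X)\cup Z$ are bases.*

This theorem takes the place of the exchange graph in Berman's charging argument.

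**Lemma 4.** *Every linear $k$-parity system is $(\frac{k+1}2,\,2,\,k^2)$-comparable.*

**Proof.** Let $S,C,u,w$ satisfy (1) with $q=2$ and $L=k^2$. Work in the span of the vectors of $S\cup C$, modulo the span of the vectors of $S\cap C$. Extend the vectors of $S\setminus C$ to a basis $B$, and those of $C\setminus S$ to a basis $A$. Each added vector is owned by a new dummy element of weight zero. The owners partition $A$ and $B$ into blocks of size at most $k$. For a vector $b\in B$, let $w(b)$ be the weight of its owner.

We maintain a set $U\subseteq B$ and a union $A'$ of blocks of $A$, such that $U\cup A'$ is a basis. Initially $U=\emptyset$ and $A'=A$. While $U\ne B$, let $s$ be a heaviest element that owns a vector of $B\setminus U$. Let $Y$ be the set of all its vectors in $B\setminus U$. Modulo the span of $U$, both $A'$ and $B\setminus U$ are bases. Apply Theorem 3 to them to get $X$ and $Z$. Then replace $U$ by $U\cup Z$ and $A'$ by $A'\setminus X$, which preserves the invariant.

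Consider one such step, and let $\bar X$ be the set of owners of $X$. We have $|\bar X|\le|Y|\le k$ and $|Z|=|X|\le k^2$. Since $(B\setminus Z)\cup X$ is a basis, we get a feasible set from $S$ by deleting the non-dummy owners of $Z$ and adding the non-dummy elements of $\bar X$. By (1) and the choice of $s$,
$$u^2(\bar X)\le w(s)^2+\sum_{b\in Z\setminus Y}w(b)^2\le w(s)\big(w(s)+w(Z\setminus Y)\big).$$
If $w(s)>0$, we sum the inequality $2u(o)\le u(o)^2/w(s)+w(s)$ over $o\in\bar X$ and get
$$2u(\bar X)\le w(s)+w(Z\setminus Y)+|Y|\,w(s)=w(s)+w(Z).$$
If $w(s)=0$, then $u(\bar X)=0$ and the same bound holds.

At the end $U=B$, so $A'=\emptyset$. Thus the sets $X$ partition $A$ and the sets $Z$ partition $B$. Each element is chosen as $s$ at most once. Summing over all steps,
$$2u(C\setminus S)\le w(S\setminus C)+w(B)\le(k+1)\,w(S\setminus C).\qquad∎$$

Theorem 2 and Lemma 4 give our first result.

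**Theorem 5.** *For fixed $k$ and $\epsilon>0$, linear $k$-parity systems admit deterministic polynomial-time algorithms with ratio $\frac{k+1}2+\epsilon$ for linear functions, $\frac{k+3}2+\epsilon$ for monotone submodular functions, and $\frac{k+5}2+\frac2{k+1}+\epsilon$ for non-negative submodular functions.*

## 3 Improved Bounds under Partition Matroids

When an exchange graph exists, Algorithm A benefits from larger exchanges. The main step is to show that local optimality implies the existence of prices. Each element $s$ of the current solution splits its value into a share $g_{os}$ for each neighbor $o$, and a common share $a_s$. Each $o$ collects its own shares, and the common shares of all its neighbors but one.

**Lemma 6.** *Let $k\ge2$ and $t\ge1$ be integers. Consider a bipartite graph with sides $O$ and $R$ and maximum degree at most $k$. Let $\psi:O\to\mathbb R_+$ and $\varphi:R\to\mathbb R_+$ satisfy $\psi(X)\le\varphi(N(X))$ for all $X\subseteq O$ with $|X|\le k^{4t}$. Then there are non-negative numbers $a_s$ for $s\in R$, and $g_{os}$ for the edges $os$, such that*
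$$a_s+\sum_{o\in N(s)}g_{os}\le\Big(1+\frac1t\Big)\varphi(s)\qquad\text{for all }s\in R,\tag{3}$$
$$\sum_{s\in N(o)}g_{os}+\sum_{s\in N(o)\setminus\{s_0\}}a_s\ge\psi(o)\qquad\text{for all edges }os_0.\tag{4}$$

**Proof.** Suppose not. Farkas' lemma gives non-negative multipliers $c_s$ for (3) and $r_{os}$ for (4). Writing $r_o=\sum_sr_{os}$, they satisfy
$$r_o\le c_s\ \text{ for all edges }os,\qquad\sum_{o\in N(s)}(r_o-r_{os})\le c_s\ \text{ for all }s,\tag{5}$$
$$\sum_or_o\psi(o)>\Big(1+\frac1t\Big)\sum_sc_s\varphi(s).\tag{6}$$
The cone defined by (5) is rational and (6) is strict, so we may take the multipliers to be integers.

**Building a digraph.** Make $c_s$ copies of each $s\in R$ and $r_o$ copies of each $o\in O$. Assign each copy of $o$ to one neighbor of $o$, with $r_{os}$ copies assigned to $s$. For each $s$, add arcs in two stages.

- There are $\sum_{o\in N(s)}(r_o-r_{os})$ copies of neighbors of $s$ that are not assigned to $s$. Join them to distinct copies of $s$, by arcs directed away from the copies of $s$.
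- For each $o\in N(s)$, join the $r_{os}$ copies of $o$ assigned to $s$ to distinct copies of $s$ that are not yet adjacent to a copy of $o$. Direct these arcs toward the copies of $s$.

Both stages are possible by (5). Every vertex has degree at most $k$ and out-degree at most $1$. Moreover:

$(*)$ For each edge $os$, every copy of $o$ is adjacent to exactly one copy of $s$, and every copy of $s$ is adjacent to at most one copy of $o$.

**Cutting it into small pieces.** Since out-degrees are at most $1$, each weakly connected component has a vertex $z$ that is reachable from all its vertices. Define the *depth* of an $R$-copy as the number of $R$-copies on its shortest directed path to $z$. Select all $R$-copies whose depth lies in one residue class modulo $t$, choosing the class of least total $\varphi$-value. This value is at most $\frac1t\sum_sc_s\varphi(s)$. Delete the outgoing arc, if any, of each selected copy.

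A simple directed path visits $z$ at most once. So it splits into at most two parts, in each of which the $R$-copies have consecutive depths. After the deletions, a selected copy can occur only at the end of the path. Hence the path has at most $2t-1$ $R$-copies, and fewer than $4t$ vertices. Each new component again has a vertex reachable from all its vertices, so it has at most $k^{4t}$ vertices.

To restore $(*)$, replace each deleted arc from a copy of $s$ by an arc from a fresh copy of $s$, with the same head. The total $\varphi$-value of all $R$-copies is now at most $(1+\frac1t)\sum_sc_s\varphi(s)$.

**Applying the hypothesis.** Fix a component, and let $\alpha(o)$ and $\beta(s)$ be the numbers of copies of $o$ and $s$ in it. By $(*)$, we have $\beta(s)\ge\alpha(o)$ for every edge $os$. So for each $j\ge1$, the set $X_j=\{o:\alpha(o)\ge j\}$ has $|X_j|\le k^{4t}$ and $N(X_j)\subseteq\{s:\beta(s)\ge j\}$. Summing $\psi(X_j)\le\varphi(N(X_j))$ over $j$ gives $\sum_o\alpha(o)\psi(o)\le\sum_s\beta(s)\varphi(s)$. Summing this over the components contradicts (6). ∎

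**Lemma 7.** *Let $k\ge2$, $q\ge1$ and $0<\lambda\le k$ satisfy $j^q\ge\lambda(j-1)$ for $j=1,\dots,k$. Then for every integer $t\ge1$, every $k$-exchange system is $(\rho,q,k^{4t+1})$-comparable for every rational $\rho\ge(1+\frac1t)\,k\lambda^{-1/q}$.*

**Proof.** Let $S,C,u,w$ satisfy (1). Then Lemma 6 applies to the exchange graph, with $O=C\setminus S$, $R=S\setminus C$, $\psi=u^q$ and $\varphi=w^q$. Give each edge the charge
$$h_{os}=\Big(\frac{a_s}\lambda+g_{os}\Big)^{1/q}.$$

We first show that $\sum_sh_{os}\ge u(o)$ for each $o$. If $o$ is isolated, then $u(o)=0$ by (1). Otherwise number its neighbors so that $a_1\ge\dots\ge a_d$, and put $a_{d+1}=0$. The function $\Gamma(x)=(\sum_jx_j^{1/q})^q$ on $\mathbb R^d_+$ is concave and homogeneous of degree one, so it is superadditive. It also satisfies $\Gamma(x)\ge\sum_jx_j$. Writing $a=\sum_j(a_j-a_{j+1})\mathbf 1_{\{1,\dots,j\}}$, we get
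$$\Gamma(a)\ge\sum_j(a_j-a_{j+1})\,j^q\ge\lambda\sum_j(a_j-a_{j+1})(j-1)=\lambda\sum_{j\ge2}a_j.$$
Together with (4), this gives
$$\Big(\sum_jh_{oj}\Big)^q=\Gamma\Big(\frac a\lambda+g_{o\,\cdot}\Big)\ge\sum_{j\ge2}a_j+\sum_jg_{oj}\ge u(o)^q.$$

Next fix $s$. Pad the shares $g_{os}$ with zeros until there are $k$ of them. By concavity, $\lambda\le k$ and (3),
$$\sum_oh_{os}\le k\Big(\frac{a_s}\lambda+\frac1k\sum_og_{os}\Big)^{1/q}\le k\lambda^{-1/q}\Big(1+\frac1t\Big)w(s).$$
Summing the charges over all edges proves the lemma. ∎

**Theorem 8.** *Let $\rho_k=k/2$ for $k\ge4$, and let $\rho_3=1.5297$. For fixed $k\ge3$ and $\epsilon>0$, $k$-exchange systems admit deterministic polynomial-time algorithms with ratio $\rho_k+\epsilon$ for linear functions, $\rho_k+1+\epsilon$ for monotone submodular functions, and $\rho_k+2+1/\rho_k+\epsilon$ for non-negative submodular functions. In particular, these ratios hold under $k$ partition matroid constraints.*

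**Proof.** For $k\ge4$ take $q=2$ and $\lambda=4$. The condition of Lemma 7 reads $(j-2)^2\ge0$, and $k\lambda^{-1/q}=k/2$.

For $k=3$ take $q=1.631>\log_36$ and $\lambda=3$. Then $2^q\ge3$, $3^q\ge6$, and $3^{1-1/q}<1.5297$.

In both cases, take $t$ large and apply Theorem 2. ∎

## 4 A Matching Lower Bound for Exchange Systems

**Theorem 9.** *Fix $k\ge3$ and $\epsilon>0$. No randomized algorithm for $k$-exchange systems that makes polynomially many oracle queries has ratio $\frac k2-\epsilon$ for the objective $f(S)=|S|$, or ratio $\frac1{1-e^{-2/k}}-\epsilon$ for monotone submodular functions.*

We hide a large feasible set in a system that looks like a uniform matroid, as was done for $k$-extendible systems in [FHK1]. The additional difficulty here is that every pair of feasible sets needs an exchange graph. The next lemma supplies these graphs; it is proved in Appendix B. Multigraphs may have loops.

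**Lemma 10.** *For every $k\ge3$, $\zeta\in(0,\frac12)$ and integer $\tau\ge1$, there is a function $F:\mathbb Z_+\to\mathbb Z_+$ with the following properties.*

1. *$F(v)=v$ for $v\le\tau$, the difference $F(v)-v$ is non-decreasing, and $F(v)/v\to\frac k2-\zeta$.*
2. *For all $h\ge0$ and $j\ge1$ there is a multigraph with $j$ vertices and $F(h+j)-F(h)$ edges, in which each vertex meets at most $k$ edges, and any $v$ vertices induce at most $F(h+v)-F(h)$ edges.*

Fix a large integer $m$ and a set $H\subseteq V$ of size $F(m)$. Call the elements of $H$ *hidden* and the others *ordinary*. Define
$$\mathcal I_H=\{S:\ |S\setminus H|\le m,\ \ |S\cap H|\le F(m-|S\setminus H|)\}.$$
This family is closed under taking subsets, and it contains $H$.

**Claim 11.** *$\mathcal I_H$ is a $k$-exchange system.*

**Proof.** Let $S\in\mathcal I_H$ have $a$ hidden and $b$ ordinary elements, and let $C\in\mathcal I_H$ have $a'$ and $b'$. Match as many hidden elements of $C\setminus S$ as possible to hidden elements of $S\setminus C$, and do the same for ordinary elements. These pairs are isolated edges of the exchange graph, and swapping them changes neither count. If $a'\ge a$ and $b'\ge b$, or if $a'\le a$ and $b'\le b$, no further edges are needed.

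Suppose $a'>a$ and $b'<b$. Take the multigraph of Lemma 10 with $h=m-b$ and $j=b-b'$. Identify its vertices with the unmatched ordinary elements of $S\setminus C$. Identify $(a'-F(h))^+$ unmatched hidden elements of $C\setminus S$ with distinct edges; this is possible because $a\le F(h)$ and $a'\le F(h+j)$. In the exchange graph, join each of these elements to its endpoints. An exchange that deletes $v$ vertices inserts at most $F(h+v)-F(h)$ identified edges. The result has $b-v$ ordinary elements and at most $F(h+v)$ hidden ones, so it is feasible.

Suppose $a'<a$ and $b'>b$. Take $h=m-b'$ and $j=b'-b$. Identify the vertices with the unmatched ordinary elements of $C\setminus S$, and identify $(a-F(h))^+$ unmatched hidden elements of $S\setminus C$ with distinct edges. Again join edges to their endpoints. An exchange that inserts $y$ vertices keeps only those identified edges that are induced by the other $j-y$ vertices. The result has $b+y$ ordinary elements and at most $F(h+j-y)=F(m-b-y)$ hidden ones, so it is feasible. ∎

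**Proof of Theorem 9.** Choose $\tau$ so that the algorithm makes at most $n^\tau$ queries for large $n$. Keep $\zeta$, $\tau$ and $m$ fixed, let $n\to\infty$, and choose $H$ uniformly at random.

The family $\mathcal I_H$ agrees with the uniform matroid of rank $m$ on every set $S$ with $|S\cap H|\le\tau$ or $|S|>F(m)$. A fixed set of bounded size contains more than $\tau$ hidden elements with probability $O(n^{-\tau-1})$. Run the algorithm against the uniform matroid, and take a union bound over its queries and its output. With probability $1-o(1)$, the run on $\mathcal I_H$ is identical and returns at most $m$ elements. The optimum is $F(m)$. Taking $\zeta$ small and $m$ large proves the first statement.

For the second statement let $K=F(m)-\tau$ and $\beta=1-1/K$, and define
$$Q(a)=\begin{cases}\beta^a,&0\le a\le\tau,\\ \beta^\tau\big(1-(a-\tau)/K\big),&\tau\le a\le F(m).\end{cases}$$
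This sequence is non-negative, non-increasing and convex, and $Q(a)\le\beta^a$. Hence
$$f_H(S)=\min\big\{1-\zeta,\ 1-\beta^{|S\setminus H|}\,Q(|S\cap H|)\big\}$$
is monotone and submodular. It equals $\min\{1-\zeta,1-\beta^{|S|}\}$ whenever $|S\cap H|\le\tau$ or $\beta^{|S|}\le\zeta$. By the same union bound, the expected value of the output is at most $1-\beta^m+o(1)$, whereas $f_H(H)=1-\zeta$. Finally, $1-\beta^m\to1-e^{-2/k}$ as $m\to\infty$ and then $\zeta\to0$. ∎

## References

[B] P. Berman. A $d/2$ approximation for maximum weight independent set in $d$-claw free graphs. SWAT 2000.

[BK] P. Berman and P. Krysta. Optimizing misdirection. SODA 2003.

[CGL+] S. Chen, Y. Gao, K. Lin, X. Sun and J. Zhang. The optimal approximation threshold for nonnegative DR-submodular maximization under down-closed convex constraints. arXiv:2612.50790.

[FHK1] M. Feldman, C. Harshaw and A. Karbasi. Greed is good: near-optimal submodular maximization via greedy optimization. COLT 2017.

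[FHK2] M. Feldman, C. Harshaw and A. Karbasi. How do you want your greedy: simultaneous or repeated? JMLR, 2023.

[FNSW] M. Feldman, J. Naor, R. Schwartz and J. Ward. Improved approximations for $k$-exchange systems. ESA 2011.

[FW] M. Feldman and J. Ward. Submodular maximization over a matroid $k$-intersection: multiplicative improvement over greedy. arXiv:2602.08473.

[G] C. Greene. A multiple exchange property for bases. Proc. Amer. Math. Soc., 1973.

[HM] M. Hajiaghayi and D. Mittal. Settling the approximability of $k$-set packing, $k$-dimensional matching, and $k$-matroid intersection. arXiv:2612.07662.

[LMNS] J. Lee, V. S. Mirrokni, V. Nagarajan and M. Sviridenko. Non-monotone submodular maximization under matroid and knapsack constraints. STOC 2009.

[LSV] J. Lee, M. Sviridenko and J. Vondrák. Submodular maximization over multiple matroids via generalized exchange properties. Math. Oper. Res., 2010.

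[N] M. Neuwohner. The limits of local search for weighted $k$-set packing. IPCO 2022.

[OS] T. Oki and T. Schwarcz. Generalizing the multiple exchange property for matroid bases. Preprint, 2025.

[ST] N. Singer and T. Thiery. Submodular maximization over many matroids via ordered local search. arXiv:2607.00843.

[TW] T. Thiery and J. Ward. An improved approximation for maximum weighted $k$-set packing. SODA 2023.

[TX] W. Tong and Y. Xu. Breaking the $\sqrt3$ barrier for maximum weighted 3-set packing. arXiv:2610.10036.

[TZ] M. Taziki and R. Zenklusen. Improved approximation for weighted $k$-set packing via a simple two-phase approach. arXiv:2611.20724.

[W] J. Ward. A $(k+3)/2$-approximation algorithm for monotone submodular $k$-set packing and general $k$-exchange systems. STACS 2012.

[WYY] C. Wang, D. Yu and W. Yu. A $(3/2+\varepsilon)$-approximation for weighted 3-set packing. arXiv:2611.28541.

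## A Missing Proofs from Section 2

**Proof of Theorem 3.** Let $G$ be the $B\times A$ matrix whose columns express the vectors of $A$ in the basis $B$, and let $G'=G^{-1}$. For $X\subseteq A$ and $Z\subseteq B$ of equal size, $(B\setminus Z)\cup X$ is a basis if and only if $\det G[Z,X]\ne0$. Likewise, $(A\setminus X)\cup Z$ is a basis if and only if $\det G'[X,Z]\ne0$.

Let $A_1,\dots,A_p$ be the blocks, and consider the polynomial
$$\pi(z)=\det\Big(\sum_{i=1}^pz_i\,G[Y,A_i]\,G'[A_i,Y]\Big).$$
It has degree at most $|Y|$. Also $\pi(1,\dots,1)=1$, because $GG'=I$. Replace every positive power of $z_i$ by $z_i$. This gives a non-zero multilinear polynomial that agrees with $\pi$ on $\{0,1\}^p$. Take a monomial of it whose support $J$ is minimal under inclusion. Then $|J|\le|Y|$ and $\pi(\mathbf 1_J)\ne0$. Put $X=\bigcup_{i\in J}A_i$ and $P=G[B,X]\,G'[X,B]$, so that $\det P[Y,Y]\ne0$.

Let $D$ be the diagonal matrix of indeterminates $(d_b)_{b\in B}$. We use the identity $\det(I+UW)=\det(I+WU)$, the fact that $G'[X,B]\,G[B,X]=I$, and the Cauchy–Binet formula:
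$$\det(I+DP)=\det\big(G'[X,B]\,(I+D)\,G[B,X]\big)=\sum_{|Z|=|X|}\det G'[X,Z]\,\det G[Z,X]\prod_{b\in Z}(1+d_b).$$
Comparing the coefficients of $\prod_{b\in Y}d_b$ gives
$$0\ne\det P[Y,Y]=\sum_{Z\supseteq Y,\ |Z|=|X|}\det G'[X,Z]\,\det G[Z,X].$$
Any non-zero term provides the required set $Z$. ∎

## B Missing Proofs from Section 4

For a vertex set $U$ of a multigraph, let $\operatorname{exc}(U)$ be the number of edges induced by $U$, minus $|U|$.

**Claim 12.** *Fix $k\ge3$ and $\zeta\in(0,\frac12)$. There are a constant $c\in(0,1)$ and a function $j_0$ such that the following holds. For all integers $j\ge1$ and $0\le r<(\frac k2-1-\zeta)j+1$, there is a multigraph $G_{j,r}$ with $j$ vertices and $j+r$ edges, in which each vertex meets at most $k$ edges, and:*

*(a) if $|U|=xj$, then $\operatorname{exc}(U)\le rx\,(1-c(1-x))$;*

*(b) if $|U|\le g$ and $j\ge j_0(g)$, then $\operatorname{exc}(U)\le0$.*

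**Proof.** The multigraph will be a cycle with $r$ evenly spaced chords. For $r=0$ the cycle alone suffices, so assume $r\ge1$.

**Choosing the chords.** Take a uniformly random perfect matching of the points of $\mathbb Z_{2r}$. For $W\subseteq\mathbb Z_{2r}$, let $\sigma(W)$ be the number of maximal cyclic intervals of $W$, taken to be $0$ if $W=\mathbb Z_{2r}$. Let $\chi(W)$ be the number of matched pairs with exactly one point in $W$. Put $c_0=10^{-3}$. We show that with probability more than $\frac12$,
$$\sigma(W)+\chi(W)\ge c_0\min\{|W|,\,2r-|W|\}\qquad\text{for all }W.\tag{7}$$

By complementation, it suffices to consider $y=|W|\le r$. A violating set has $y>1/c_0$ and $\sigma(W),\chi(W)<c_0y$. Specify the starting points of its intervals, their lengths, and its points that are matched outside $W$. There are at most $(e/c_0)^{3c_0y}(2r/y)^{c_0y}$ choices. The remaining $y'\ge(1-c_0)y$ points must be matched among themselves. For even $y'$ this has probability
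$$\binom r{y'/2}\Big/\binom{2r}{y'}\le\binom{2r}{y'}^{-1/2}\le(2r/y)^{-(1-c_0)y/2}.$$
Since $2r/y\ge2$, the product of the two bounds is at most $(3/4)^y$. Its sum over $y>1000$ is less than $\frac12$.

Next fix $g$. There are $O(r^\sigma)$ sets of size at most $g$ with $\sigma$ intervals. Each contains more than $\sigma$ matched pairs with probability $O(r^{-\sigma-1})$. So for every $r$ we can fix a matching that satisfies (7) and also
$$\text{every }W\text{ with }|W|\le\bar g(r)\text{ contains at most }\sigma(W)\text{ matched pairs},\tag{8}$$
where $\bar g(r)\to\infty$ as $r\to\infty$.

**The case $2r\le(k-2)j$.** Take a cycle on $\mathbb Z_j$, which is a loop if $j=1$ and a double edge if $j=2$. Place point $i\in\{0,\dots,2r-1\}$ at vertex $\lfloor ij/(2r)\rfloor$, and add a chord for each matched pair. Each vertex receives at most $k-2$ points, so it meets at most $k$ edges.

Property (a) is clear if $x\in\{0,1\}$. Otherwise, let $U$ consist of $\alpha\ge1$ cyclic intervals, and let $W$ be the set of points placed in $U$. Then $\sigma(W)\le\alpha$ and $\big||W|-2rx\big|\le\alpha$. Hence
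$$\operatorname{exc}(U)=-\alpha+\frac{|W|-\chi(W)}2\le rx-\frac{\alpha+\chi(W)}2.$$
By (7), $\alpha+\chi(W)\ge c_0\big(2rx(1-x)-\alpha\big)$, and so $\alpha+\chi(W)\ge c_0\,rx(1-x)$. This proves (a) for any $c\le c_0/2$.

For (b), let $|U|\le g<j$, so that $|W|\le kg$. There is $r_0$, depending on $g$, such that (8) gives $\operatorname{exc}(U)\le0$ whenever $r\ge r_0$. If $r<r_0$ and $j>r_0g$, then $\operatorname{exc}(U)\le rx<1$.

**The remaining case.** The bound on $r$ forces $2r=(k-2)j+1$ and $j<1/(2\zeta)$. Thus (b) is vacuous once $j_0\ge1/\zeta$. Use the same cycle, and place $k-2$ points at each vertex. One point is left over; turn its pair into a loop at the vertex holding its partner. For non-empty proper $U$,
$$\operatorname{exc}(U)\le-1+\frac{(k-2)|U|+1}2\le rx-\frac12.$$
Since $r\le k/(4\zeta)$, this proves (a) for any $c\le\zeta/k$. ∎

**Proof of Lemma 10.** We set $F(v)=v+\lfloor E(v)\rfloor$, where $E$ is a convex piecewise linear function with $E(0)=0$ that bends very slowly.

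Let $c$ and $j_0$ be as in Claim 12. Put $\tau_0=\tau$, and define recursively $g_i=4\tau_i/c$ and $\tau_{i+1}=\tau_i+j_0(g_i)$. Choose slopes $0=e_0<e_1<\dots<e_p=\frac k2-1-\zeta$ such that $e_1<1/g_0$, and $e_{i+1}\le(1+\frac c2)e_i$ for $i\ge1$. Let $E$ have slope $0$ on $[0,\tau_0]$, slope $e_i$ on $[\tau_{i-1},\tau_i]$ for $1\le i<p$, and slope $e_p$ beyond $\tau_{p-1}$. Property 1 is immediate.

For property 2, let $r=\lfloor E(h+j)\rfloor-\lfloor E(h)\rfloor$, which is less than $e_pj+1$. We use the multigraph $G_{j,r}$. Consider a non-empty set $U$ of size $v=xj$. Write $\Delta(v)=E(h+v)-E(h)$ and $\theta=E(h)-\lfloor E(h)\rfloor$. Since $\operatorname{exc}(U)$ is an integer, it suffices to show that $\operatorname{exc}(U)\le\theta+\Delta(v)$. Let $e_l$ be the largest slope of $E$ on $(h,h+j)$.

Suppose first that $\Delta(v)\ge e_lv/(1+c)$. Then
$$\Delta(j)\le\Delta(v)+e_l(j-v)\le\frac{1+c(1-x)}x\,\Delta(v).$$
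As $r\le\theta+\Delta(j)$, property (a) gives $\operatorname{exc}(U)\le\theta+\Delta(v)$.

Now suppose that $\Delta(v)<e_lv/(1+c)$, so that $l\ge1$. We show that $\operatorname{exc}(U)\le0$.

- If $l=1$, then $h<\tau_0$, so $E(h)=0$ and $r\le e_1j$. From $\Delta(v)\ge e_1(v-\tau_0)$ we get $v\le g_0$. Hence $\operatorname{exc}(U)\le rx\le e_1v<1$.
- If $l\ge2$, then $h<\tau_{l-2}$, since otherwise every slope on the interval is at least $e_{l-1}\ge e_l/(1+c)$. Also $h+j>\tau_{l-1}$, so $j\ge j_0(g_{l-2})$. From $\Delta(v)\ge e_{l-1}(v-\tau_{l-2})$ we get $(1+c)(v-\tau_{l-2})<(1+\frac c2)v$, and so $v\le g_{l-2}$. Property (b) applies. ∎
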